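\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\DeclareMathOperator{\interior}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\epsilon}{\varepsilon}

\title{Anomalous quasi-Anosov diffeomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every torus of dimension at least $18$ carries a quasi-Anosov diffeomorphism that is not Anosov, answering a question of Ma\~n\'e and Hiraide.
\end{abstract}

\section{Introduction}

By the work of Franks and Manning \cite{Man}, the Anosov diffeomorphisms of the torus $\T^n=\R^n/\Z^n$ are conjugate to hyperbolic automorphisms. Sometimes a weaker hypothesis gives the same conclusion. A homeomorphism is called \emph{expansive} if, for some $\eta>0$, any two distinct points are taken to a distance greater than $\eta$ by some positive or negative iterate. On $\T^2$ expansivity alone is enough, by the classification of Lewowicz and Hiraide \cite{L,Hi90}. In every dimension, expansivity together with the shadowing property is enough \cite{Hi89}.

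Between the expansive and the Anosov diffeomorphisms there is a class introduced by Ma\~n\'e. A diffeomorphism $f$ of a closed manifold is \emph{quasi-Anosov} if
\[
 \sup_{k\in\Z}\|Df^k(v)\|=\infty\quad\hbox{for every tangent vector }v\neq0.
\]
These diffeomorphisms satisfy axiom A and form the $C^1$ interior of the set of expansive diffeomorphisms \cite{Ma75,Ma77}. Franks and Robinson \cite{FR} found one that is not Anosov on the connected sum of two three-dimensional tori. Ma\~n\'e and Hiraide asked whether every quasi-Anosov diffeomorphism of $\T^n$ is Anosov, see \cite{Hi92} and the introduction of \cite{RUV}. Rodriguez Hertz, Ures and Vieitez \cite{RUV} proved that this is so for $n=3$, and the three-dimensional case was further described in \cite{FRH}. As far as we know, the question has remained open for every $n\geq4$.

Here we give a negative answer for all $n\geq18$ (Theorem \ref{mainteo}). The examples are $C^\infty$, are homotopic to hyperbolic automorphisms and have wandering points. Thus not even robust expansivity implies the conjugacy with a linear map.

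The plan comes from Artigue's papers \cite{Ar,Ar3} and from \cite{FR}. In \cite{Ar} a fixed point of a derived from Anosov is replaced by an anomalous local model, whose stable sets do not form a foliation. A perturbation in a wandering tube then puts these sets in good position with respect to a one-dimensional unstable foliation. In those papers the other end of the tube is a second torus. We shall build an anomalous model that can replace a \emph{sink}. The tube then ends in a ball, and the manifold does not change.

\section{The example}

First we construct an attracting ball in which no tangent vector has a bounded full orbit and at least two directions are expanded at every point. The dimension of its stable spaces is not constant. Next we prove that a flow can be moved away from such a family of spaces if there is no homotopical obstruction. Last, we put the ball in place of the sink of an inverse derived from Anosov and move the incoming unstable foliation.

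Smooth means $C^\infty$, and \emph{near} a set means on some neighborhood of it. For a diffeomorphism $g$ and a vector field $Y$ we write $g^*Y(p)=Dg_p^{-1}Y(g(p))$.

\subsection{Three expanding pieces}

The first piece is a product of Klein bottles. Let $K$ be the quotient of $\R^2$ by the group generated by $(s,t)\mapsto(s+1,-t)$ and $(s,t)\mapsto(s,t+1)$. On the flat four-manifold $A=K\times K$ consider the affine expanding map
\[
 \mu(s_1,t_1,s_2,t_2)=(3s_1,2t_1,3s_2,2t_2).
\]
The vector fields $S_1=\partial/\partial s_1$ and $S_2=\partial/\partial s_2$ are well defined and parallel. Let $L\subset TA$ be the line bundle spanned by $\pm\partial/\partial t_2$. Let $T=\{t_1=t_2=0\}=(\R/\Z)^2$ and let $\rho\colon A\to T$ be the retraction that forgets $t_1,t_2$. We embed $A$ in $\R^4\times\R^4\times\{0\}\subset\R^9$ and denote by $\pi$ the nearest point projection of a tubular neighborhood onto $A$.

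The other two pieces will cancel the homology of $T$. One of them uses a branched one-manifold in the sense of Williams \cite{Wi}. Let $G\subset\R^2$ be the union of two simple loops $a,b$ based at the origin $o$. The loop $a$ is a smoothly immersed arc whose interior lies in the open left half-plane and whose two ends are infinitely tangent to the horizontal axis at $o$. The loop $b$ is its mirror image. A path that alternates between $a^{\pm1}$ and $b^{\pm1}$ is a smoothly immersed curve. The tangent lines of $G$ form a continuous line field $\ell$, whose orientation is reversed along $a$ and along $b$. Define $\varphi\colon G\to G$ by
\[
 a\mapsto ababa^{-1},\qquad b\mapsto bababa^{-1}b^{-1},
\]
parametrized smoothly so that tangent vectors are expanded by a factor of at least $2$.

Both ends of $a$ are sent to the initial segment of $a$, and likewise for $b$. Hence we can require that, near $o$, $\varphi$ is a smooth function of the horizontal coordinate only. Away from $o$ we compose $\varphi$ with a smooth retraction onto $G$, which is vertical on the four branches close to $o$. This extends $\varphi$ to a smooth map on an open neighborhood $\Sigma$ of $G$ with
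\[
 \varphi(\Sigma)=G,\qquad D\varphi(T\Sigma)\subset\ell.
\]
We extend $\ell$ continuously to $\Sigma$. Note that $D\varphi$ preserves the orientation of $\ell_o$ and that in homology
\begin{equation}\label{eqHom}
 \varphi_*a=\varphi_*b=a+2b.
\end{equation}
Shrinking $\Sigma$, take $\omega\colon\Sigma\to\R/\Z$ with $\omega(o)=0$ and degree one on $a$ and on $b$. By (\ref{eqHom}), near $G$ the maps $\omega\circ\varphi$ and $3\omega$ are homotopic relative to $o$.

To treat the second and third pieces together, add an isolated point: $G_+=G\sqcup\{*\}$ and $\Sigma_+=\Sigma\sqcup\{*\}$, with $\varphi(*)=*$ and $\ell_*=0$. Points of $\R^2\times\Sigma_+$ are written $w=(z,x)$, and $\partial_1,\partial_2$ are the coordinate fields of the factor $\R^2$. The continuous distribution
\[
 F=T\R^2\oplus\ell
\]
has rank $3$ on one component and rank $2$ on the other. Let
\[
 D=\{|z|\leq4\},\qquad C=\{1\leq|z|\leq4\}.
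\]
Take three disjoint closed discs $D_1,D_2,D_3\subset\{|z|<1\}$ with centers $z_j$ and a common radius $4/\lambda$. Put
\[
 \beta_j(z)=\lambda(z-z_j),\qquad \hat\beta_j=\beta_j\times\varphi,\qquad C_j=\beta_j^{-1}(C),
\]
\[
 P=D\setminus\bigcup_j\beta_j^{-1}\{|z|<1\}.
\]
Then $P$ is a disc with three holes, and $C,C_1,C_2,C_3$ are disjoint collars of its boundary circles. With $\arg z\in\R/\Z$ define, for $z\neq0$,
\[
 i_0(z,x)=(\arg z,\omega(x))\in T\ \hbox{ if }x\in\Sigma,\qquad i_0(z,*)=(0,\arg z)\in T.
\]

We will attach $D\times G_+$ to $A$ in the homotopy class of $i_0$ without collapsing any vector of $F$. A \emph{formal $F$-immersion} is a continuous bundle map $F\to TA$ that is injective on each fiber. A smooth map $i$ into $A$ is an \emph{$F$-immersion} if $Di|_F$ is a formal $F$-immersion. We use the following case of Gromov's theorem on open ample relations, see \cite[Section 2.4.3]{Gr} or \cite[Theorem 18.4.1]{EM}:
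\begin{quote}
Every formal $F$-immersion is homotopic, through formal $F$-immersions, to the derivative of an $F$-immersion. If it is already such a derivative near a closed set, the homotopy can be taken constant near that set.
\end{quote}
To see that the theorem applies, note first that injectivity on $F$ is an open condition on $1$-jets. Now fix the restriction of a jet to a tangent hyperplane $H$. If $F\subset H$, or if the restriction is not injective on $F\cap H$, then all or none of its extensions satisfy the condition. Otherwise, the condition says that the image of a given vector of $F\setminus H$ avoids a subspace of dimension at most $2$ in a space of dimension $4$. The complement of such a subspace is connected and its convex hull is the whole space. Thus the relation is ample.

\begin{lem}\label{lemPieces}
There are $F$-immersions $i$ and $J$ into $A$, defined near $C\times G_+$ and near $P\times G_+$ respectively, and a smooth map $I$ into $\R^9$, defined near $D\times G_+$, such that:
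\begin{enumerate}
\item $i$ is homotopic to $i_0$, $J=\mu\circ i$ near $C\times G_+$ and $J=i\circ\hat\beta_j$ near $C_j\times G_+$;
\item $\pi\circ I=i$ near $C\times G_+$, and $I=i$ for $|z|\geq3$;
\item $I$ is an embedding near $\{|z|\leq2\}\times G_+$, and the image of this compact set is disjoint from $A\cup I(\{2<|z|\leq4\}\times G_+)$;
\item there are non-zero vectors $\xi_u(w)\in T_{i(w)}A$ and $\zeta_u(w)\in T_{J(w)}A$, continuous in $w$ and $u\in[0,1]$, and a continuous function $c>0$, with
\[
 \xi_0=S_1,\quad \xi_1=Di(\partial_1),\quad \zeta_0=cS_1,\quad \zeta_1=DJ(\partial_1),
\]
\[
 \zeta_u=D\mu(\xi_u)\hbox{ on }C\times G_+,\qquad
 \zeta_u=\lambda\,\xi_u\circ\hat\beta_j\hbox{ on }C_j\times G_+.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Near $C\times G$ the line bundles $\ell$ and $i_0^*L$ are isomorphic, because both have orientation character $\omega$ mod $2$. Let $\Phi_0$ be a formal $F$-immersion over $i_0$ that sends $\partial_1,\partial_2$ to $S_1,S_2$ and $\ell$ into $L$. Gromov's theorem gives a homotopy $\Phi_u$ ending at $\Phi_1=Di|_F$ for an $F$-immersion $i$.

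Define
\[
 I(z,x)=(\chi_1(z)\,i(z,x),\chi_2(z))\in\R^8\times\R.
\]
Here $\chi_1$ is a cut-off function equal to $1$ near $C$ and supported close to $C$. The function $\chi_2$ is small, smooth and radial, strictly decreasing in $|z|\in[0,3]$ and zero for $|z|\geq3$. Since $9>2\cdot4$, an arbitrarily small perturbation supported in $|z|<3$ makes $I$ an embedding near $\{|z|\leq5/2\}\times G_+$. The last coordinate separates the image of $|z|\leq2$ from $A$ and from the image of $|z|\geq5/2$. This gives item 3. We replace $i$ by $\pi\circ I$, which gives item 2. This is a $C^1$-small change, so $i$ is still an $F$-immersion and $\Phi_u$ can be prolonged to end at the new $Di|_F$. We parametrize $\Phi_u$ so that it is constant for $u\geq1/2$.

Next we construct a formal $F$-immersion $\Psi_0$ near $P\times G_+$ that satisfies, for $u=0$,
\begin{equation}\label{eqBoundary}
 \Psi_u=D\mu\circ\Phi_u\hbox{ near }C\times G_+,\qquad
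 \Psi_u=\Phi_u\circ D\hat\beta_j\hbox{ near }C_j\times G_+.
\end{equation}
The circle valued function $\sum_j\arg(z-z_j)$ is homotopic near $P$ to a function $\vartheta$ equal to $3\arg z$ near $C$ and to $\arg(z-z_j)$ near $C_j$. Using the homotopy between $3\omega$ and $\omega\circ\varphi$, choose a circle valued function $\omega'(z,x)$ equal to $3\omega(x)$ near $C\times G$, to $\omega(\varphi(x))$ near each $C_j\times G$, and to $0$ for $x=o$. The base map of $\Psi_0$ is the map into $T$ given by
\[
 J_0(z,x)=(\vartheta(z),\omega'(z,x)),\qquad J_0(z,*)=(0,\vartheta(z)).
\]
Send $\partial_1,\partial_2$ to $cS_1,cS_2$, where $c>0$ equals $3$ near $C\times G_+$ and $\lambda$ near each $C_j\times G_+$.

It remains to define $\Psi_0$ on $\ell$. As before, $\ell\cong J_0^*L$ near $P\times G$. Along $P\times\{o\}$ both bundles have constant trivializations, since $\omega'=0$ there. The maps $D\varphi$ and $D\mu$ preserve the corresponding orientations. Hence the isomorphisms $\ell\to J_0^*L$ prescribed by (\ref{eqBoundary}) near the four connected sets $C\times G$, $C_j\times G$ are positive multiples of a single global isomorphism. A partition of unity extends them, and $\Psi_0$ is defined.

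By homotopy extension we obtain formal $F$-immersions $\Psi_u$, $u\leq1/2$, satisfying (\ref{eqBoundary}). Near the four collars, $\Psi_{1/2}$ is the derivative of $\mu\circ i$ or of $i\circ\hat\beta_j$. The relative form of Gromov's theorem continues the homotopy, keeping (\ref{eqBoundary}), up to $\Psi_1=DJ|_F$. This gives item 1.

Finally, let $\xi_u(w)$ be the parallel transport of $\Phi_u(\partial_1)$ along the path described by its base point from time $u$ to time $1$. Define $\zeta_u(w)$ from $\Psi_u$ in the same way. Item 4 follows from (\ref{eqBoundary}), because $S_1$ is parallel and $\mu$ is affine.
\end{proof}

\subsection{An anomalous sink}

We first assemble the pieces into a non-invertible map. Consider the compact set
\[
 X=A\cup I(D\times G_+)\subset\R^9.
\]

\begin{prop}\label{propMap}
There is a smooth map $\psi\colon\R^9\to\R^9$ with image in $X$ such that:
\begin{enumerate}
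\item if $D\psi(v)\neq0$ then $\|D\psi^k(v)\|\to\infty$ as $k\to+\infty$;
\item $D\psi$ has rank at least $2$ at every point of $X$;
\item there are continuous maps $Y\colon X\to\R^9$ and $H\colon[0,1]\times X\to\R^9$ with
\[
 H_0(p)=Y(\psi(p)),\quad H_1(p)=D\psi_p(Y(p)),\quad H_\tau(p)\notin\ker D\psi_{\psi(p)}
\]
for all $p\in X$ and $\tau\in[0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct a map $\psi_0$ with these properties near $X$. Then we show that a power of it extends to $\R^9$.

\emph{Step 1: the map near $X$.}
Near $D\times G_+$ define a smooth map $J'$ as $I\circ\hat\beta_j$ for $z\in D_j$ and as $J$ elsewhere. The two formulas agree near $\partial D_j\times G_+$, by items 1 and 2 of Lemma \ref{lemPieces}. Also, $\pi\circ J'=J$ near $P\times G_+$.

By item 3 of the lemma, near $I(\{|z|\leq2\}\times G_+)$ there is a smooth map $q$ into $\R^2\times\Sigma_+$ with $q\circ I=\mathrm{id}$. For a small $\delta>0$ define
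\[
 \psi_0=\left\{\begin{array}{ll}
 \mu\circ\pi&\hbox{near }A\cup I(\{1-\delta\leq|z|\leq4\}\times G_+),\\
 J'\circ q&\hbox{near }I(\{|z|\leq1-2\delta\}\times G_+).
 \end{array}\right.
\]
Near the rest of $X$ both formulas take values in $A$, and on that part of $X$ they agree. There we interpolate them with a partition of unity and project by $\pi$. We obtain a smooth map $\psi_0$ from an open neighborhood $N$ of $X$ into $X$, with $\psi_0|_A=\mu$ and $\psi_0\circ I=J'$ on $D\times G_+$.

Call a vector \emph{legal} if it is tangent to $A$ or has the form $DI(v)$ with $v\in F$ based in $D\times G_+$. Locally, $\psi_0$ either takes values in $A$ or equals $I\circ\hat\beta_j\circ q$. Thus every vector in the image of $D\psi_0$ is legal. The maps $DI$ and $DJ$ are injective on $F$, so $D\psi_0$ sends non-zero legal vectors to non-zero legal vectors.

The forward orbit of such a vector either enters $TA$, where it is expanded by $D\mu$, or is the image under $DI$ of a sequence in $F$ obtained by applying the maps $D\hat\beta_j$. These maps expand $F$ uniformly, and $DI|_F$ is bounded below on $D\times G_+$. In both cases the norms tend to infinity. At each point of $X$ there is a plane of legal vectors. This proves items 1 and 2 for $\psi_0$.

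\emph{Step 2: the homotopy.}
Let $\sigma_p\colon T_{\pi(p)}A\to\R^9$ be a continuous family of right inverses of $D\pi_p$, equal to the inclusion for $p\in A$. Take a continuous $u\colon D\to[0,1]$ with $u=1$ for $|z|\leq1$ and $u=0$ for $|z|\geq2$. Put $Y=S_1$ on $A$, and at $p=I(w)$, $w=(z,x)$, put
\[
 Y(p)=\left\{\begin{array}{ll}
 DI(\partial_1)&\hbox{if }|z|\leq1,\\
 \sigma_p(\xi_{u(z)}(w))+u(z)\big(DI(\partial_1)-\sigma_p(Di(\partial_1))\big)&\hbox{if }z\in C.
 \end{array}\right.
\]
For $|z|\geq2$ this is $\sigma_p(S_1)$, so $Y$ is well defined and continuous. For $z\in C$ we have $D\pi(Y)=\xi_{u(z)}(w)$.

Consider the segment
\[
 H'_\tau(p)=(1-\tau)Y(\psi_0(p))+\tau D\psi_0(Y(p)).
\]
If $p\in A$, or $p=I(w)$ with $|z|\geq2$, it equals $(1+2\tau)S_1$. If $p=I(w)$ with $|\beta_j(z)|\leq1$, it equals $(1-\tau+\tau\lambda)DI(\partial_1)$. These are non-zero legal vectors, and at such points we put $H=H'$.

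Now let $p=I(w)$ with $z\in P$ and $|z|\leq2$. Define $u'=u\circ\beta_j$ on $C_j$ and $u'=0$ on the rest of $P$. By item 4 of the lemma,
\[
 D\pi(H'_0(p))=c(w)^{-1}\zeta_{u'(z)}(w),\qquad D\pi(H'_1(p))=\zeta_{u(z)}(w).
\]
These vectors are joined by the path of non-zero vectors
\[
 \gamma_\tau=\Big(\frac{1-\tau}{c(w)}+\tau\Big)\,\zeta_{(1-\tau)u'(z)+\tau u(z)}(w).
\]
Put
\[
 H_\tau(p)=H'_\tau(p)+\sigma_{\psi_0(p)}\big(\gamma_\tau-D\pi(H'_\tau(p))\big).
\]
The correction vanishes for $\tau=0,1$. It also vanishes where $u=u'$, in particular for $|z|=2$ and for $|\beta_j(z)|=1$. So $H$ is continuous and has the required ends. The point $\psi_0(p)$ lies in $A\cup I(C\times G_+)$, near which $\psi_0=\mu\circ\pi$. Hence $D\psi_0(H_\tau(p))=D\mu(\gamma_\tau)\neq0$. This proves item 3 for $\psi_0$.

The three items also hold for each power $\psi_0^k$. Indeed, $\ker D\psi_0^k=\ker D\psi_0$ by item 1, and for item 3 we concatenate the paths $D\psi_0^j\big(H_\tau(\psi_0^{k-1-j}(p))\big)$, $j=0,\dots,k-1$.

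\emph{Step 3: a power of $\psi_0$ is null-homotopic.}
Let $\hat X$ be the space obtained by attaching $D\times G_+$ to $A$ along $\{3\leq|z|\leq4\}\times G_+$ by the map $i$. It has the homotopy type of a connected finite complex of dimension $4$. The map $I$ and the inclusion of $A$ induce $\hat I\colon\hat X\to X$. The formulas of Step 1 give a continuous $r\colon N\to\hat X$ with $\psi_0=\hat I\circ r$. The map $\hat\psi=r\circ\hat I$ equals $\mu$ on $A$, $\hat\beta_j$ on $D_j\times G_+$ and $J$ on the rest. Since $\psi_0^{k+1}=\hat I\circ\hat\psi^k\circ r$, it is enough to show that a power of $\hat\psi$ is null-homotopic.

We begin with integral homology. Give $K$ its usual cell structure, with a vertex, an $s$-loop, a $t$-loop and a $2$-cell. The last two cells span a direct summand $\Z\xrightarrow{2}\Z$ of the chain complex. The cellular map $(s,t)\mapsto(3s,2t)$ acts on this summand as multiplication by $2$, which is chain homotopic to zero. Taking tensor products we get $\mu_*=\mu_*\rho_*$ on $H_*(A)$. Thus $\mu_*$ vanishes on $\ker\rho_*$.

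The group $H_*(\hat X,A)$ is free with basis
\[
 D\times o,\quad D\times *,\quad D\times a,\quad D\times b.
\]
Let $\partial\colon H_*(\hat X,A)\to\tilde H_{*-1}(A)$ be the boundary map. As $i$ is homotopic to $i_0$, the map $\rho_*\partial$ sends the first two elements to a basis of $H_1(T)$ and the last two to the same generator of $H_2(T)$. It follows that the cokernel of $\partial$ is generated by $\ker\rho_*$, and that the kernel of $\partial$ is contained in the span of $D\times(a-b)$. On $H_*(\hat X,A)$ the map $\hat\psi$ acts by $D\times y\mapsto3\,D\times\varphi_*y$, so it kills $D\times(a-b)$ by (\ref{eqHom}).

Therefore $\hat\psi$ acts as zero on the kernel and on the cokernel of $\partial$. By the exact sequence of the pair, $\hat\psi^2$ acts as zero on $\tilde H_*(\hat X)$. By the universal coefficient sequence, $\hat\psi^4$ acts as zero on reduced cohomology with any constant coefficients.

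The group $\pi_1(\hat X)$ is a quotient of $\pi_1(A)$ in which the two $s$-loops are trivial. Each $t$-loop is conjugated to its inverse by an $s$-loop, so its square is trivial in $\pi_1(\hat X)$. Hence $\hat\psi$ is trivial on $\pi_1(\hat X)$ and lifts to the universal cover. Suppose that $\hat\psi^k$ lifts to the $(j-1)$-connected cover of $\hat X$, $j\geq2$. The obstruction to lifting it further to the $j$-connected cover lies in $H^j(\hat X;\pi_j(\hat X))$. It vanishes after composing with $\hat\psi^4$, so $\hat\psi^{k+4}$ lifts. Thus $\hat\psi^{13}$ lifts to the $4$-connected cover, and it is null-homotopic by dimension.

\emph{Step 4: the extension.}
Using a null-homotopy of $\psi_0^{14}\colon N\to X$ and a cut-off function, we get a continuous map $\R^9\to X$ that equals $\psi_0^{14}$ near $X$ and is constant outside a compact set. Approximate it by a smooth map $\psi_1\colon\R^9\to N$, without changing it near $X$. Put $\psi=\psi_0\circ\psi_1$. Its image lies in $X$, its derivative takes only legal values, and it equals $\psi_0^{15}$ near $X$. So it has the three properties.
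\end{proof}

We make this map invertible as in the H\'enon family. The compactness argument in the next proof is the usual one for quasi-Anosov systems, compare \cite{Ma77}. For a smooth map $g$ let $E^s$ be the set of tangent vectors with bounded forward orbit. Each fiber $E^s_p$ is a linear subspace.

\begin{prop}\label{propSink}
For $n\geq18$ there are an orientation preserving smooth diffeomorphism $g$ of $\R^n$ and a closed round ball $B$, with $g(B)\subset\interior B$, such that:
\begin{enumerate}
\item no non-zero vector based in $\Lambda=\bigcap_{k\geq0}g^k(B)$ has a bounded full orbit;
\item over $B$ the set $E^s$ is closed and its fibers have codimension at least $2$;
\item there is a path $Y_\tau$, $\tau\in[0,1]$, of continuous vector fields on $B$, nowhere in $E^s$, with $Y_0=g^*Y_1$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\R^n=\R^9\times\R^9\times\R^{n-18}$ define
\[
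 g_\epsilon(x,y,y')=(\psi(x)+\epsilon y,\,-\epsilon x,\,\epsilon y').
\]
For $\epsilon>0$ this is a diffeomorphism with Jacobian $\epsilon^n$. Regard $X$ as a subset of the first factor and let $B$ be a ball containing $X$ in its interior. Every neighborhood of $X$ contains $g_\epsilon(B)$ for small $\epsilon$. Write $v_k=Dg_\epsilon^k(v)$.

We claim that there are $m\geq1$ and $\epsilon_0>0$ such that
\begin{equation}\label{eqFinite}
 \max_{0\leq k\leq2m}\|v_k\|>2\|v_m\|
\end{equation}
whenever $0\leq\epsilon\leq\epsilon_0$, $v$ is based in $B$ and $v_m\neq0$. Otherwise, normalize $\|v_m\|=1$, shift the indices by $m$ and pass to a limit with $m\to\infty$ and $\epsilon\to0$. We obtain a bounded sequence $(w_k)_{k\in\Z}$ with $w_{k+1}=Dg_0(w_k)$ and $w_0\neq0$. This contradicts item 1 of Proposition \ref{propMap}.

A non-zero bounded full orbit contains a vector whose norm is more than half of the supremum. This is excluded by (\ref{eqFinite}), which proves item 1. In a bounded forward orbit, such a vector must occur before time $m$. Hence there is a constant $c_0$, independent of $\epsilon\in[0,\epsilon_0]$, such that over $B$
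\[
 E^s(g_\epsilon)=\{v:\|v_k\|\leq c_0\|v\|\hbox{ for all }k\geq0\}.
\]
So the set of pairs $(\epsilon,v)$ with $v\in E^s(g_\epsilon)$ is closed. Moreover, $E^s(g_0)=\ker Dg_0$.

Extend the maps $Y$ and $H$ of Proposition \ref{propMap} continuously to $B$, with values in $\R^n$, and put
\[
 H^\epsilon_\tau=H_\tau+(1-\tau)(Y\circ g_\epsilon-H_0)+\tau(Dg_\epsilon(Y)-H_1).
\]
For $\epsilon=0$ this equals $H_\tau$ on $X$. By the closedness just proved and compactness, there is a neighborhood $U\subset B$ of $X$ such that, for all small $\epsilon$ and all $p\in U$, the space $E^s_p(g_\epsilon)$ has codimension at least $2$ and $H^\epsilon_\tau(p)\notin E^s_{g_\epsilon(p)}(g_\epsilon)$.

Fix such an $\epsilon>0$ with $g_\epsilon(B)\subset\interior U$ and let $g=g_\epsilon$. On $U$ the fields $p\mapsto Dg_p^{-1}H^\epsilon_\tau(p)$ join $g^*Y$ to $Y$ and avoid $E^s$. Since $E^s$ is invariant, pulling back by $g$ gives items 2 and 3 on all of $B$.
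\end{proof}

\subsection{Removing the tangencies}

In this subsection $O$ is a closed Riemannian manifold of dimension at least $3$. We say that two smooth vector fields on $O$ are \emph{isotopic} if one is the image of the other by a diffeomorphism smoothly isotopic to the identity. The method is Gromov's convex integration, applied in small angular steps as in his theorem on directed embeddings \cite{Gr,EM}. We give the details because our maps must be diffeomorphisms.

\begin{lem}\label{lemCorr}
Let $V,Y$ be smooth vector fields and let $\alpha$ be a continuous $1$-form with $\alpha(Y)>0$. Let $\cC\subset TO$ be an open set, invariant under multiplication by positive numbers, such that each fiber $\cC_p$ contains $Y(p)$ and is star-shaped about it. Suppose that for every $p$ the vector $V(p)$ is in the convex hull of $\cC_p\cap\{\alpha>0\}$. Then $V$ is isotopic to a vector field with values in $\cC$.
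\end{lem}

\begin{proof}
By compactness, the hypotheses still hold if we replace $\cC$ by $\cC\cap\{\alpha(v)>\delta\|v\|\}$ for a small $\delta>0$. We do so and let $\cQ$ be its fiberwise convex hull, which is open. Cover $O$ by finitely many compact sets, each contained in a chart whose first coordinate $t$ satisfies $dt>0$ on $\cQ$. Let $K_1$ be one of them. By induction it is enough to prove the following: if $V$ takes values in $\cQ$, and in $\cC$ over a compact set $K_0$, then some isotopic field takes values in $\cQ$, and in $\cC$ over $K_0\cup K_1$.

We work in the chart of $K_1$. Only directions matter, so we normalize all vectors of $\cQ$, including $V$ and $Y$, by $dt=1$. Consider the compact set $K'=\{p\in K_1:V(p)\notin\cC\}$. Near each of its points, $V$ is a convex combination of smooth local sections of $\cC$. By a partition of unity we can write
\[
 V=\sum_{j=0}^mc_jZ_j,\qquad c_j\geq0,\qquad\sum_{j=0}^mc_j=1,
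\]
with smooth coefficients. Here $Z_0=V$ and $c_0=0$ near $K'$. For $j\geq1$ the support of $c_j$ is compact in the chart and $Z_j$ is a section of $\cC$ defined near it.

Choose smooth functions $\eta,\eta_0,\dots,\eta_m$ with values in $[0,1]$ as follows. The function $\eta$ has compact support in the chart and equals $1$ near the supports of $c_1,\dots,c_m$. Each $\eta_j$ equals $1$ on the support of $c_j$. The function $\eta_0$ vanishes on $K'$. For $j\geq1$, $\eta_j$ is supported where $\eta=1$ and $Z_j$ is defined. Put
\[
 Z=(1-\eta)V+\eta Y,\qquad Z_j'=Z+\eta_j(Z_j-Z).
\]
Then $V=\sum_jc_jZ'_j$. The segments $[Z,Z'_j]$ lie in $\cQ$, and they reduce to $V$ outside the support of $\eta$. Over $K_0\cup K_1$ they lie in $\cC$, because there each of them is contained in a segment joining $Y$ to a vector of $\cC$.

Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $a_j=\sum_{l<j}c_l$. For $\epsilon>0$ and $s\in[0,1]$ define
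\[
 \gamma(p,s)=Z+\sum_{j=0}^m\chi\Big(\frac{s-a_j}{\epsilon}\Big)\chi\Big(\frac{a_{j+1}-s}{\epsilon}\Big)(Z'_j-Z),
\]
and extend it with period one in $s$. This map is smooth. At most one term of the sum is non-zero, so $\gamma$ takes values in the segments above. Its mean value $\bar\gamma(p)$ tends uniformly to $V(p)$ as $\epsilon\to0$. For a large $k$ define
\[
 \theta(p)=p+\frac1k\int_0^{k\,t(p)}\big(\gamma(p,s)-\bar\gamma(p)\big)\,ds.
\]
The added term has compact support in the chart and is of order $1/k$. The map $\theta$ preserves each level of $t$, and on the levels it is uniformly $C^1$-close to the identity. Hence it is a diffeomorphism, and scaling the added term gives an isotopy to the identity. For fixed $\epsilon$,
\[
 D\theta_p(V(p))=\gamma(p,k\,t(p))+\big(V(p)-\bar\gamma(p)\big)
\]
up to a uniform error of order $1/k$. The segments $[Z,Z_j']$ do not depend on $\epsilon$ or $k$, and $\cC,\cQ$ are open. Taking first $\epsilon$ small and then $k$ large, the field $\theta_*V$ has the required properties.
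\end{proof}

\begin{prop}\label{propMove}
Let $\cE\subset TO$ be a closed set whose fibers are linear subspaces of codimension at least $2$. Suppose that a smooth vector field $V$ is homotopic, through continuous non-singular fields, to a field that is nowhere in $\cE$. Then $V$ is isotopic to a field that is nowhere in $\cE$.
\end{prop}

\begin{proof}
Choose smooth unit fields $Y_0=V/\|V\|,Y_1,\dots,Y_m$ such that consecutive ones form an angle less than $\pi/3$ and $Y_m$ is nowhere in $\cE$. We show by induction that $V$ is isotopic to a field $V_j$ forming an angle less than $2\pi/3$ with $Y_j$. Start with $V_0=V$.

Given $V_j$, it is nowhere opposite to $Y_{j+1}$. So the form
\[
 \alpha=\langle V_j/\|V_j\|+Y_{j+1},\,\cdot\,\rangle
\]
is positive on both fields. Let $\cC$ be the set of non-zero vectors forming an angle less than $2\pi/3$ with $Y_{j+1}$. If $w\in\ker\alpha_p$ is a long vector orthogonal to $Y_{j+1}(p)$, then both $V_j(p)\pm w$ lie in $\cC_p\cap\{\alpha>0\}$. Thus Lemma \ref{lemCorr} gives $V_{j+1}$.

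Finally, take $\alpha$ positive on $V_m$ and $Y_m$, and let
\[
 \cC_p=\{v:[v,Y_m(p)]\cap\cE_p=\emptyset\}=T_pO\setminus\big(\cE_p-[0,\infty)Y_m(p)\big).
\]
This is a cone, star-shaped about $Y_m(p)$, and $\cC$ is open because $\cE$ is closed. The complement of $\cC_p$ lies in the proper subspace $\cE_p+\R Y_m(p)$. Hence the convex hull of $\cC_p\cap\{\alpha>0\}$ is the whole half-space $\{\alpha>0\}$, and Lemma \ref{lemCorr} applies to $V_m$.
\end{proof}

\subsection{The sink inside a derived from Anosov}

Fix $n\geq18$. We recall Smale's derived from Anosov construction \cite{Sm} in the form that we need. The polynomial $x^n-x^{n-1}-\dots-x-1$ has one root greater than $1$ and all the others inside the unit circle \cite{Br}. Let $M\in SL(n,\Z)$ be the inverse of the square of its companion matrix. In suitable linear coordinates $(x,y)\in\R^{n-1}\times\R$ we have $M(x,y)=(M_ux,\nu y)$, where $0<\nu<1$ and $M_u$ expands the Euclidean norm. Let $e$ be the constant vector field $\partial/\partial y$ on $\T^n$.

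Let $\chi\colon[0,\infty)\to[0,1]$ be smooth and non-increasing, equal to $1$ near $0$, with small support. Let $\kappa$ be a smooth odd function with small support such that $\kappa'>-\nu$ and $\kappa'=2-\nu$ near $0$. We also ask that, for some $\delta>0$, $\kappa'$ is non-increasing on $[0,\delta]$ and non-positive on $[\delta,\infty)$. Modify $M$ near the origin of $\T^n$ to
\[
 h(x,y)=\big(M_ux,\ \nu y+\chi(\|x\|)\kappa(y)\big).
\]
This is a local diffeomorphism homotopic to $M$, hence a diffeomorphism. The origin is a sink of $f_0=h^{-1}$. Let $R$ be the complement of its basin.

\begin{lem}\label{lemDA}
The derivative of $f_0$ sends $e$ to a positive multiple of $e$. Every vector not parallel to $e$ has an unbounded backward orbit under $f_0$. At the points of $R$ the vector $e$ has an unbounded forward orbit.
\end{lem}

\begin{proof}
We have $Dh(e)=(\nu+\chi\kappa')e$, and $Dh$ acts as $M_u$ on $\R^n/\R e$. This gives the first two claims. As $R$ is compact and invariant, for the third it is enough to show that the set $Q=\{\nu+\chi\kappa'\geq1\}$ is contained in the basin.

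Let $(x,y)\in Q$, say with $y\geq0$. By the monotonicity of $\chi$ and $\kappa'$, the segment $\{M_u^{-1}x\}\times[0,y]$ lies in $Q$. Its image by $h$ therefore contains $(x,y)$, that is, $f_0(x,y)$ lies in this segment. So the $f_0$-orbit of $(x,y)$ converges to a fixed point $(0,y_\infty)$ with $\{0\}\times[0,y_\infty]\subset Q$. On this last segment the derivative of $h$ is at least $1$, and it equals $2$ near the origin. Hence $y_\infty=0$.
\end{proof}

Identify the ball $B$ of Proposition \ref{propSink}, preserving orientation, with a small round ball about the sink. Then $g|_B$ and $f_0|_B$ are orientation preserving embeddings of $B$ in $\interior B$. By the disc theorem \cite[Chapter 8, Theorem 3.1]{Hir} there is a smooth isotopy $k_s$ of $\T^n$, compactly supported in $\interior B$, with $k_0=\mathrm{id}$ and $k_1\circ f_0=g$ on $B$. Define
\[
 f_1=k_1\circ f_0,\qquad B'=f_0^{-1}(B).
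\]
Then $f_1=g$ on $B$ and $f_1=f_0$ near $\T^n\setminus\interior B'$. Every $f_1$-orbit outside $R$ enters $B$. The \emph{wandering tube} is the open set
\[
 W=\T^n\setminus(R\cup\Lambda).
\]
Its orbit space $O=W/f_1$ is the closed manifold obtained from the annulus $B'\setminus\interior B$ by gluing its boundary spheres with $f_1$.

The manifold $O$ carries two structures. First, the vectors with bounded forward $f_1$-orbit define a set $\cE\subset TO$. By Proposition \ref{propSink} it is closed and its fibers are subspaces of codimension at least $2$. Second, the direction of $e$ on the annulus is preserved by the gluing, so it defines a smooth oriented line field on $O$. Let $V$ be a smooth vector field that spans it positively.

\begin{lem}\label{lemFormal}
The field $V$ is homotopic, through non-singular fields, to a field that is nowhere in $\cE$.
\end{lem}

\begin{proof}
Call a path $Y_\tau$ of continuous non-singular vector fields on $B'$ \emph{admissible} if $Y_0=f_1^*Y_1$. Fix a continuous $\tau\colon B'\to[0,1]$ equal to $0$ on $\partial B'$ and to $1$ on $B$. For an admissible path, the field $p\mapsto Y_{\tau(p)}(p)$ is compatible with the gluing and defines a non-singular field on $O$.

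The space of non-singular fields on the ball $B'$ is homotopy equivalent to $S^{n-1}$, so it is connected and simply connected. Given two admissible paths, join their final fields by a path and their initial fields by the pull-back of that path. Filling the resulting square, we obtain a homotopy through admissible paths. Thus all admissible paths give homotopic fields on $O$.

The pull-back by $f_1$ of the path in Proposition \ref{propSink} is admissible, and it gives a field that is nowhere in $\cE$. Another admissible path goes from $f_1^*e$ to $f_0^*e$ through the fields $(k_s\circ f_0)^*e$, and then linearly to $e$. On $\partial B'$ all its fields are positive multiples of $e$. Therefore, deforming $\tau$ linearly to the constant $1$ gives a homotopy of oriented line fields on $O$, from the one given by this path to the one spanned by $V$.
\end{proof}

\begin{teo}\label{mainteo}
For every $n\geq18$ there is a $C^\infty$ quasi-Anosov diffeomorphism of $\T^n$ that is homotopic to a hyperbolic automorphism and has wandering points. In particular, it is not Anosov and it is not conjugate to an Anosov diffeomorphism.
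\end{teo}

\begin{proof}
By Lemma \ref{lemFormal} and Proposition \ref{propMove} there is a diffeomorphism $\theta$ of $O$, isotopic to the identity, such that $\theta_*V$ is nowhere in $\cE$. Lifting the isotopy we get a diffeomorphism $\tilde\theta$ of $W$ that commutes with $f_1$. Let $\tilde V$ be the lift of $V$. It is parallel to $e$ outside $B$.

The lifted isotopy from the identity to $\tilde\theta^{-1}$ is generated by a time dependent vector field on $W$. This field is bounded for a complete metric lifted from $O$. Multiply it by a smooth function equal to $1$ on $B$ and to $0$ outside $B'$, and integrate. Points move a bounded distance, so we obtain a diffeomorphism $\Theta$ of $W$ such that, for some $j$,
\[
 \Theta=\mathrm{id}\hbox{ on }W\setminus f_1^{-j}(B),\qquad
 \Theta=\tilde\theta^{-1}\hbox{ on }W\cap f_1^j(B).
\]
Define
\[
 f=\left\{\begin{array}{ll}
 \Theta^{-1}\circ f_1\circ\Theta&\hbox{on }W,\\
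 f_1&\hbox{on }R\cup\Lambda.
 \end{array}\right.
\]
Since $\tilde\theta$ commutes with $f_1$, we have $f=f_0$ near $R$ and $f=g$ near $\Lambda$. Thus $f$ is a smooth diffeomorphism of $\T^n$. It agrees with $f_0$ outside a ball $f_0^{-l}(B)$, so it induces $M^{-1}$ on the fundamental group and is homotopic to $M^{-1}$. The points of $W$ are wandering.

Let $v\neq0$ be a tangent vector. If it is based in $R$, its orbit is unbounded by Lemma \ref{lemDA}. If it is based in $\Lambda$, its orbit is unbounded by Proposition \ref{propSink}. Suppose that it is based in $W$. The orbit of its base point approaches $R$ in the past and $\Lambda$ in the future. The line field spanned by $\Theta^{-1}_*\tilde V$ is $f$-invariant. Near $R$ it is spanned by $e$, and near $\Lambda$ by $\tilde\theta_*\tilde V$.

If $v$ is not in this line field, its remote backward iterates are not parallel to $e$, and they are unbounded by Lemma \ref{lemDA}. If $v$ is in this line field, its remote forward iterates are non-zero multiples of $\tilde\theta_*\tilde V$. By the choice of $\theta$ they are not in $E^s$, so they are unbounded. This proves that $f$ is quasi-Anosov.

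The last assertion holds because Anosov diffeomorphisms of tori are conjugate to hyperbolic automorphisms \cite{Man}, which have no wandering points.
\end{proof}

Being quasi-Anosov and sending a closed ball into its interior are both $C^1$-open conditions. Hence for $n\geq18$ there is a non-empty $C^1$-open set of expansive diffeomorphisms of $\T^n$, all homotopic to a hyperbolic automorphism and none conjugate to it. In particular, the shadowing property cannot be removed from the theorem of \cite{Hi89}, even for smooth maps in a hyperbolic homotopy class.

The number $18$ comes from general position in $\R^9$ followed by the doubling in Proposition \ref{propSink}, and we do not claim that it is optimal. What is the least dimension of a torus with a quasi-Anosov diffeomorphism that is not Anosov? Is there one on $\T^4$?

\end{document}
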